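\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\CE}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Partition regularity in infinite integral domains}
\author{Claude}
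\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over every infinite integral domain of characteristic different from $2$, the equation $ax^2+by^2+cz^2=0$ is partition regular in the pair $(x,y)$ as soon as one of $-ac$ and $-bc$ is a nonzero square in the field of fractions and $abc\neq0$. Over countable domains it is density regular in this pair. This covers all rings of integers and answers two questions of Donoso, Ferr\'e Moragues, Koutsogiannis and Sun. We deduce it from a recurrence theorem, with the optimal lower bound, for rational maps having at most one irreducible quadratic factor. The proof uses no analytic number theory. Its main tool is a mixing property for actions of the affine group of a field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Partition and density regularity}
Rado's theorem \cite{Rado} decides which linear equations have a monochromatic solution in every finite coloring of $\N$. No such criterion is known for quadratic equations in three variables. The standard test case is the question of Erd\H{o}s and Graham about $x^2+y^2=z^2$ (see \cite{Gr}), which has been answered only for two colors \cite{HKM}. Much of the recent progress concerns a weaker property, in which only two of the variables have to share a color. For an integral domain $D$ we write $D^\times:=D\setminus\{0\}$.

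\begin{definition}
An equation $q(x,y,z)=0$ is \emph{partition regular over $D$ in $(x,y)$} if every finite coloring of $D^\times$ admits a solution in distinct elements $x,y,z\in D^\times$ such that $x$ and $y$ have the same color.
\end{definition}

Frantzikinakis and Host \cite{FH17} established this property over $\N$ for $ax^2+by^2+cz^2=0$ when $-ac$, $-bc$ and $-(a+b)c$ are all squares. Sun \cite{S18,S23} proved it over the ring of integers of any number field in which these three numbers are squares. Over $\N$, Frantzikinakis, Klurman and Moreira removed the third condition \cite{FKM1}, and then showed that either of the first two is enough \cite{FKM2}. Donoso, Ferr\'e Moragues, Koutsogiannis and Sun \cite{DFKS} removed the third condition over imaginary quadratic rings of integers, for $a,b,c\in\Z$. They asked whether their theorem holds for real quadratic fields, and whether it holds when only one of $-ac$, $-bc$ is a square.

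We answer both questions affirmatively, and show that no assumption on the arithmetic of the ring is needed.

\begin{theorem}\label{th1}
Let $D$ be an infinite integral domain of characteristic different from $2$, and let $a,b,c\in D^\times$. If $-ac$ or $-bc$ is a square in the field of fractions of $D$, then $ax^2+by^2+cz^2=0$ is partition regular over $D$ in $(x,y)$.
\end{theorem}

As in the papers above, the reason is a density statement. Let $D$ be countable. A \emph{multiplicative F\o lner sequence} is a sequence $\Phi=(\Phi_M)$ of nonempty finite subsets of $D^\times$ with $|\Phi_M\cap x\Phi_M|/|\Phi_M|\to1$ for all $x\in D^\times$. Such sequences exist, since one can clear denominators in a F\o lner sequence for the multiplicative group of the field of fractions. For $\Lambda\subseteq D^\times$ put
\[
\overline d_\Phi(\Lambda):=\limsup_{M\to\infty}\frac{|\Lambda\cap\Phi_M|}{|\Phi_M|},
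\]
and call $\Lambda$ \emph{multiplicatively large} if $\overline d_\Phi(\Lambda)>0$ for some $\Phi$.

\begin{definition}
An equation $q(x,y,z)=0$ is \emph{density regular over $D$ in $(x,y)$} if for every multiplicatively large $\Lambda$ it has a solution in distinct elements $x,y,z\in D^\times$ with $x,y\in\Lambda$.
\end{definition}

\begin{theorem}\label{th1density}
Under the hypotheses of Theorem~\ref{th1}, if $D$ is countable, then $ax^2+by^2+cz^2=0$ is density regular over $D$ in $(x,y)$.
\end{theorem}

For example, the theorems apply to $x^2+y^2=3z^2$ over $\Z[\sqrt3]$, to $x^2+2y^2+z^2=0$ over $\Z[i]$, and to $x^2+Ty^2=z^2$ over $\Z[T]$ or over $\mathbb F_p[T]$ with $p$ odd. None of these cases is covered by the results quoted above. For $D=\Z$ we obtain a new proof of the unconditional pair theorems of \cite{FKM2,FKM1}. The method is not restricted to quadratic equations; see Theorem~\ref{thmain}.

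Some hypothesis on the coefficients is necessary \cite[Section~1.4]{FKM2}. Over $\N$ it is conjectured that it also suffices for $-(a+b)c$ to be a square \cite[Conjecture~1]{FKM2}. We do not prove this, nor do we obtain partition regularity in all three variables. These two problems are discussed in Section~\ref{further}.

\subsection{Ergodic-theoretic tools}
The proofs in \cite{DFKS,FKM2,FKM1} split multiplicative functions into aperiodic and pretentious ones. They rely on Hal\'asz's theorem, Gowers uniformity and concentration estimates, all of which have to be established anew for each class of rings. We use the following two tools instead.

\subsubsection{A mixing theorem for the affine group}
In a measure preserving action of the affine group of a field, a product of translates of dilation eigenfunctions has a weak limit when the translations tend to infinity generically (Theorem~\ref{mixing}).

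\subsubsection{Iteration along a group law}
A quadratic polynomial defines a group law on the parameter line. We move the parameter repeatedly by random elements of this group. By the mixing theorem, each move multiplies the average of a multiplicative function $f$ by nearly the same number $\kappa(f)$. Iteration removes every $f$ with $\kappa(f)\ne1$. When $\kappa(f)=1$, the average can be computed exactly.

Several ingredients come from earlier work. The reduction to a positivity property of multiplicative functions is from \cite{FH17}. The multiplicativity of a norm form was used to eliminate a quadratic factor in \cite{FH17,FKM2}, through the Daboussi--K\'atai criterion. Averages invariant under the affine group of a field were brought into Ramsey theory by Bergelson and Moreira \cite{BM}. Dilation invariance is used in \cite{FH18,TT} to turn correlations of multiplicative functions into multiple ergodic averages. Our Proposition~\ref{joint} is a variant of the joint ergodicity criterion of Frantzikinakis \cite{Fr}, which was extended to other groups in \cite{BF}.

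\subsection{Organization of the paper}
Section~\ref{statements} contains the precise statements and the deduction of Theorems~\ref{th1} and~\ref{th1density}. In Section~\ref{outline} we reduce the main theorem to Proposition~\ref{key}. Section~\ref{background} collects background from ergodic theory, and Section~\ref{secmixing} proves the mixing theorem. In Section~\ref{proofs} we prove Proposition~\ref{key} and the remaining applications.

\section{Precise statements of the main results}\label{statements}

From now on, unless stated otherwise, $D$ is a countably infinite integral domain of any characteristic and $K$ is its field of fractions.

\subsection{The main density regularity result and applications}
Fix $s\in\N$ and put $\Gamma:=(K^\times)^s$. For a nonzero element $u$ of a field and $e=(e_1,\dots,e_s)\in\Z^s$, write $u^e:=(u^{e_1},\dots,u^{e_s})$.

\begin{definition}
A tuple $R=(R_1,\dots,R_s)$ of nonzero rational functions in $K(t)$ is \emph{admissible} if the monic irreducible factors of all their numerators and denominators are linear, with the possible exception of a single quadratic polynomial.

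Given $t_0\in K\cup\{\infty\}$, put $u=t-t_0$, or $u=1/t$ if $t_0=\infty$. Let $\ell_ju^{\omega_j}$ be the leading term of the Laurent expansion of $R_j$ in $u$. We call $\omega=(\omega_1,\dots,\omega_s)$ the \emph{order} of $R$ at $t_0$. The point $t_0$ is \emph{neutral} if $(\ell_1,\dots,\ell_s)=v^\omega$ for some $v\in K^\times$.
\end{definition}

When $s=1$, every simple zero or simple pole in $K\cup\{\infty\}$ is neutral, and so is every point at which $R$ equals $1$. For $x\in D^\times$ we write $x^{-1}\Lambda:=\{k\in D^\times: xk\in\Lambda\}$.

\begin{theorem}\label{thmain}
Let $R$ be admissible with a neutral point. Let $\Lambda\subseteq D^\times$, $\delta=\overline d_\Phi(\Lambda)$ and $\eps>0$. Then there are infinitely many $t\in K$ such that, whenever $R_j(t)=x_j/y_j$ with $x_j,y_j\in D^\times$,
\[
\prod_{j=1}^s\overline d_\Phi\big(x_j^{-1}\Lambda\cap y_j^{-1}\Lambda\big)>\delta^{2s}-\eps .
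\]
\end{theorem}

The setting of the main theorem of \cite[Theorem~2.2]{DFKS} is the case in which $D$ is an imaginary quadratic ring of integers, $s=1$, and $R$ has degree $2$ with four distinct zeros and poles in $K\cup\{\infty\}$. Theorem~\ref{thmain} allows any domain, any degree and an irreducible quadratic factor.

\begin{remark}
The neutral point cannot be dispensed with. Over $\Q$, every value of $3(t^2+1)$ has odd $3$-adic valuation, so the conclusion fails for the set of integers of even $3$-adic valuation.
\end{remark}

Our first application concerns general conics. For the pair $(x,y)$, the corresponding result \cite[Theorem~2.4]{DFKS} requires three square roots.

\begin{theorem}\label{conic}
Suppose that $\operatorname{char}K\ne2$. Let $q$ be a nondegenerate ternary quadratic form over $D$ with $q(0,0,1)\neq0$. If the discriminant of one of the binary forms $q(x,0,z)$, $q(0,y,z)$ is a nonzero square in $K$, then $q(x,y,z)=0$ is density regular over $D$ in $(x,y)$.
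\end{theorem}

\begin{proof}[Proof of Theorem~\ref{conic} assuming Theorem~\ref{thmain}]
By symmetry we may assume that the hypothesis holds for $q(x,0,z)$. The smooth conic $q=0$ then meets the line $y=0$ in two distinct $K$-points. At both of them $x\ne0$, because $q(0,0,1)\neq0$. Since the conic has a $K$-point, it is the image of $\mathbb P^1$ under an isomorphism $t\mapsto(A_1(t):A_2(t):A_3(t))$, with $A_i\in K[t]$ of degree at most $2$. The function $R=A_1/A_2$ has two simple poles in $K\cup\{\infty\}$ and no others. It is therefore admissible and has a neutral point.

A line meets the conic in at most two points, so the $A_i(t)$ are distinct and nonzero for all but finitely many $t$. Let $\overline d_\Phi(\Lambda)>0$, and take such a $t$ from Theorem~\ref{thmain} with $\eps=\delta^2/2$. Clearing denominators gives a solution $(x_0,y_0,z_0)$ over $D$ with $x_0/y_0=R(t)$. For any $k\in x_0^{-1}\Lambda\cap y_0^{-1}\Lambda$, the solution $(kx_0,ky_0,kz_0)$ is as required.
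\end{proof}

\begin{proof}[Proof of Theorems~\ref{th1} and~\ref{th1density} assuming Theorem~\ref{thmain}]
For a diagonal form the two discriminants are $-4ac$ and $-4bc$, so Theorem~\ref{conic} gives Theorem~\ref{th1density}. For Theorem~\ref{th1}, pass to a countably infinite subring containing $a,b,c$ and a numerator and denominator of the square root. Some color class of this subring is multiplicatively large.
\end{proof}

Taking $s>1$ gives information about all three variables at once.

\begin{corollary}\label{triples}
Suppose that $\operatorname{char}K\neq2$, and let $\Lambda,\Lambda'\subseteq D^\times$ be multiplicatively large.
\begin{enumerate}
\item There are $x,y,z,k_1,k_2,k_3\in D^\times$ with $x^2+y^2=z^2$ such that $k_1x$, $k_1y$, $k_2y$, $k_2z$, $k_3z$, $k_3x$ all lie in $\Lambda$.
\item If $f_1,\dots,f_n$ are completely multiplicative functions from $D^\times$ to the unit circle and $\eps>0$, there are $x,y,z\in D^\times$ with $x^2+y^2=z^2$ such that all $f_i(x),f_i(y),f_i(z)$ are within $\eps$ of $1$.
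\item There are $x,y,z\in\Lambda$ and $w\in\Lambda'$ with $x^2+y^2w^2=z^2$.
\end{enumerate}
\end{corollary}

Over $\N$, part (2) is due to Azevedo and Moreira \cite{AM} and part (3) to Leng, McNamara and Mountakis \cite{LMM}. The method also shows that, suitably weighted, the values of $R$ are equidistributed with respect to all multiplicative characters simultaneously.

\begin{theorem}\label{equi}
Let $R\in K(t)$ be admissible, with a simple zero or simple pole in $K\cup\{\infty\}$. There are finitely supported probability measures $\nu_n$ on $K$, avoiding the zeros and poles of $R$, such that $\int f(R(t))\,d\nu_n(t)\to0$ for every nontrivial character $f$ of $K^\times$.
\end{theorem}

\subsection{The mixing theorem}
An \emph{affine system} is a measure preserving action of the affine group of $K$ on a standard probability space $(X,\mu)$. We denote by $S_h$ ($h\in K$) and $V_u$ ($u\in K^\times$) the composition operators given by translations and dilations, normalized so that
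\begin{equation}\label{comm}
V_uS_h=S_{uh}V_u .
\end{equation}
Let $\cI$ be the $\sigma$-algebra of translation invariant sets. A function $F$ is a \emph{dilation eigenfunction} if $V_uF=\chi(u)F$ for all $u$, where $\chi$ is a character of $K^\times$. We allow $F=0$. A sequence in $K^k$ is \emph{generic} if each proper affine subspace contains only finitely many of its terms.

\begin{theorem}\label{mixing}
Let $F_1,\dots,F_k$ be bounded dilation eigenfunctions of an affine system, and let $(a^{(n)})$ be a generic sequence in $K^k$. Then
\[
\prod_{i=1}^kS_{a_i^{(n)}}F_i\longrightarrow\prod_{i=1}^k\CE(F_i\mid\cI)\qquad\text{weakly in }L^2(\mu).
\]
\end{theorem}

No ergodicity is assumed here.

\subsection{Notation}
We write $\E_{u\in A}$ for the average over a finite set $A$, and $\CE(\cdot\mid\cY)$ for conditional expectation. Characters take values in the unit circle, and the trivial character is denoted by $1$. The compact metrizable group of characters of $\Gamma$ is denoted by $\cM$. For $\omega\in\Z^s$ we put
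\[
\cM_\omega:=\{f\in\cM: f(u^\omega)=1\text{ for all }u\in K^\times\}.
\]
A transformation $T$ acts on functions by $TF=F\circ T$. Sub-$\sigma$-algebras are taken modulo null sets.

\section{An outline for the proof of the density regularity result}\label{outline}

\subsection{Reductions}
We first apply Furstenberg's correspondence principle. Let $X=\{0,1\}^{K^\times}$, $(T_r\xi)(u)=\xi(ru)$ and $A=\{\xi:\xi(1)=1\}$. Let $\mu$ be a weak$^*$ limit point of the averages of the point masses at $T_k\one_\Lambda$ over $k\in\Phi_M$, along a subsequence on which the density of $\Lambda$ tends to $\delta$. Then $\mu$ is invariant under $D^\times$, hence under $K^\times$. Moreover $\mu(A)=\delta$, and
\begin{equation}\label{corr}
\mu\Big(\bigcap_iT_{x_i}^{-1}A\Big)\le\overline d_\Phi\Big(\bigcap_ix_i^{-1}\Lambda\Big)
\end{equation}
for any finitely many $x_i\in D^\times$. Theorem~\ref{thmain} follows by applying the next result to the product action of $\Gamma$ on $X^s$ and the set $A^s$.

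\begin{theorem}\label{recurrence}
Let $R$ be admissible with a neutral point. Let $(T_\gamma)_{\gamma\in\Gamma}$ be a measure preserving action on a probability space $(X,\mu)$. For every measurable $A$ and every $\eps>0$ there are infinitely many $t\in K$ with
\[
\mu\big(A\cap T_{R(t)}^{-1}A\big)>\mu(A)^2-\eps .
\]
\end{theorem}

The constant $\mu(A)^2$ is optimal for every nonconstant $R$, as the Bernoulli action of $\Gamma$ shows.

We now pass to the spectrum. Let $\sigma$ be a finite positive Borel measure on $\cM$. For $t\in K$ that is not a zero or pole of any $R_j$, define $\phi_t(f):=f(R(t))$. For a finite set $E\subset K$ containing these zeros and poles, let $C_E$ be the closed convex hull of $\{\phi_t:t\in K\setminus E\}$ in $L^2(\sigma)$. Put
\[
C:=\bigcap_EC_E .
\]
The set $C$ is closed and convex, hence weakly closed.

\begin{theorem}\label{spectral}
Let $R$ be admissible with a neutral point of order $\omega$. For every $\sigma$ there is a Borel set $B$ with $1\in B\subseteq\cM_\omega$ and $\one_B\in C$.
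\end{theorem}

To deduce Theorem~\ref{recurrence}, let $\sigma$ be the spectral measure of $\one_A$. Then $\mu(A\cap T_{R(t)}^{-1}A)=\int\phi_t\,d\sigma$. The mass $\sigma(\{1\})$ is the squared norm of the projection of $\one_A$ onto the invariant functions, so it is at least $\mu(A)^2$. For every $E$, the number $\sigma(B)\ge\mu(A)^2$ is a limit of convex combinations of the real numbers $\int\phi_t\,d\sigma$ with $t\notin E$. Hence one of them exceeds $\mu(A)^2-\eps$.

Finally we normalize $R$. A M\"obius substitution over $K$ preserves admissibility and does not change $C$. In the notation of the definition of a neutral point, substitute $u=1/(vt')$ and rename $t'$ as $t$. The leading term of $R$ at infinity becomes $t^{-\omega}$, so each $R_j$ is a ratio of monic polynomials. We may therefore assume that
\begin{equation}\label{normal}
R(t)=P(t)^{e}\prod_{i=1}^k(t-r_i)^{e_i},\qquad P(t)=t^2+p_1t+p_0,
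\end{equation}
where $e,e_1,\dots,e_k\in\Z^s$, the $r_i\in K$ are distinct, $P(r_i)\neq0$, and
\[
e_0:=-2e-e_1-\dots-e_k=\omega .
\]
If $R$ has no irreducible quadratic factor, we take $e=0$ and $P(t)=(t-r)^2$ with $r\notin\{r_1,\dots,r_k\}$.

\subsection{A further breakdown for Theorem~\ref{spectral}}
The group law attached to $P$ is
\[
t*\tau:=\frac{t\tau-p_0}{t+\tau+p_1}.
\]
For fixed $t$, it is a M\"obius transformation in $\tau$ of determinant $P(t)$. Let $E_0$ consist of the $r_i$ and the roots of $P$ in $K$. For $t\in K\setminus E_0$ put
\[
a_0(t):=t+p_1,\qquad a_i(t):=-r_i-\frac{P(r_i)}{t-r_i}\quad(1\le i\le k).
\]

\begin{lemma}\label{identity}
For $t\in K\setminus E_0$ we have the identity of rational functions in $\tau$
\begin{equation}\label{step}
R(t*\tau)=R(t)\,P(\tau)^e\prod_{i=0}^k(\tau+a_i(t))^{e_i}.
\end{equation}
Moreover, as $t$ runs through any enumeration of $K\setminus E_0$, the sequence $(a_0(t),\dots,a_k(t))$ is generic in $K^{k+1}$.
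\end{lemma}

\begin{proof}
If $\alpha$ is a root of $P$, then $(t-\alpha)(\tau-\alpha)=(t+\tau+p_1)(t*\tau-\alpha)$. Multiplying over the two roots gives the first of the identities
\[
P(t*\tau)=\frac{P(t)P(\tau)}{(\tau+a_0(t))^2},\qquad t*\tau-r_i=(t-r_i)\,\frac{\tau+a_i(t)}{\tau+a_0(t)}.
\]
The second follows from $p_0+r_ip_1+r_it=P(r_i)+r_i(t-r_i)$. Together they give \eqref{step}.

The only pole of $a_0$ is at $\infty$, and the only pole of $a_i$ is at $r_i$. Every nontrivial linear combination of $a_0,\dots,a_k$ is therefore nonconstant, and takes each value finitely often.
\end{proof}

In \eqref{step} the quadratic factor $P(\tau)^e$ does not depend on $t$. The factors which involve both variables are generic translates of powers of $\tau$. This allows us to apply Theorem~\ref{mixing}, and leads to the following statement.

\begin{proposition}\label{key}
Let $R$ be as in \eqref{normal} and let $\sigma$ be a probability measure. There are Borel functions $m$ and $\kappa$ on $\cM$, of modulus at most $1$, such that
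\begin{enumerate}
\item $m\in C$;
\item $\kappa\phi\in C$ for every $\phi\in C$;
\item $m=\one_{\cM_\omega}$ almost everywhere on $\{\kappa=1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{spectral} assuming Proposition~\ref{key}]
We may assume that $\sigma$ is a probability measure. By (1), (2) and convexity, $J^{-1}\sum_{j=1}^J\kappa^jm\in C$ for every $J$. These functions converge pointwise and boundedly to $\one_{\{\kappa=1\}}m$. By (3), this limit is $\one_B$ almost everywhere, where $B=\{\kappa=1\}\cap\cM_\omega$. Hence $\one_B\in C$.

If $\sigma(\{1\})>0$, then every element of $C$ equals $1$ at the trivial character, because every $\phi_t$ does. So $1\in B$. If $\sigma(\{1\})=0$, we add $1$ to $B$.
\end{proof}

\subsection{Averaging schemes}
We average over $K$ along a \emph{double F\o lner sequence}. This is a sequence $(\Psi_N)$ of nonempty finite subsets of $K^\times$ such that
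\[
\frac{|\Psi_N\cap(\Psi_N+u)|}{|\Psi_N|}\to1\quad\text{and}\quad\frac{|\Psi_N\cap u\Psi_N|}{|\Psi_N|}\to1\qquad(u\in K^\times).
\]
Every countably infinite field has one \cite[Proposition~2.4]{BM}, and we fix one from now on. No norm on $K$ is involved, so the unit group and the class group of $D$ play no role.

Since $|\Psi_N|\to\infty$, removing a fixed finite set from each $\Psi_N$ does not affect limits of bounded averages. In particular, we tacitly omit the finitely many points at which an averaged expression is undefined.

\section{Ergodic theoretical background}\label{background}

Consider a measure preserving action $(S_h)$ of a countable abelian group on a standard probability space $(X,\cX,\mu)$. A \emph{factor} is an invariant sub-$\sigma$-algebra. We use two classical decompositions.

The first is the Koopman--von Neumann decomposition (see \cite[Chapter~2]{KL}). The closed span of the eigenfunctions is $L^2(\cZ)$ for a factor $\cZ$, the \emph{Kronecker factor}, and it is already spanned by bounded eigenfunctions. If $F\perp L^2(\cZ)$, then for every $G\in L^2(\mu)$ and every F\o lner sequence $(\Theta_N)$,
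\begin{equation}\label{kvn}
\lim_{N\to\infty}\E_{h\in\Theta_N}|\langle S_hF,G\rangle|^2=0 .
\end{equation}
This does not require ergodicity.

The second is its relative version. Given a factor $\cY$, we call $F\in L^\infty(\mu)$ \emph{weakly mixing over} $\cY$ if for every $G\in L^\infty(\mu)$ and every F\o lner sequence $(\Theta_N)$,
\[
\lim_{N\to\infty}\E_{h\in\Theta_N}\big\|\CE(G\cdot S_hF\mid\cY)\big\|_2^2=0 .
\]

\begin{theorem}[Furstenberg \cite{Fu}, Zimmer \cite{Zi}; see {\cite[Chapter~3]{KL}}]\label{FZ}
Suppose that the action is ergodic. For every factor $\cY$ there is a factor $\cY^+\supseteq\cY$, the maximal compact extension of $\cY$ in $\cX$, such that $F\in L^\infty(\mu)$ is weakly mixing over $\cY$ if and only if $\CE(F\mid\cY^+)=0$.
\end{theorem}

We say that $\cX$ is \emph{weakly mixing over} $\cY$ if $\cY^+=\cY$. A \emph{$K$-system} is an action as above of the additive group of $K$. The next lemma is Furstenberg's theorem on weakly mixing extensions \cite{Fu}. We include the proof for $K$-systems.

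\begin{lemma}\label{wm}
Let an ergodic $K$-system be weakly mixing over $\cY$. Let $c_1,\dots,c_k\in K^\times$ be distinct, and let $F_1,\dots,F_k$ be bounded, with $\CE(F_j\mid\cY)=0$ for some $j$. Then
\[
\lim_{N\to\infty}\Big\|\E_{h\in\Psi_N}\prod_{i=1}^kS_{c_ih}F_i\Big\|_2=0 .
\]
\end{lemma}

\begin{proof}
We may assume that $|F_i|\le1$, and we use induction on $k$. By multilinearity, the inductive hypothesis says that in such an average with $k-1$ factors, all functions can be replaced by their conditional expectations on $\cY$, with an error $o(1)$ in $L^2$. For $k=1$ this is vacuous.

Put $v_h=\prod_iS_{c_ih}F_i$ and $F_{i,u}=\overline{F_i}\cdot S_{c_iu}F_i$. Then
\[
\langle v_{h+u},v_h\rangle=\int F_{1,u}\prod_{i=2}^kS_{(c_i-c_1)h}F_{i,u}\,d\mu .
\]
After averaging in $h$, we may replace $F_{i,u}$ by $\CE(F_{i,u}\mid\cY)$ for $i\geq2$, and then also for $i=1$. Hence
\[
\limsup_{N\to\infty}\Big|\E_{h\in\Psi_N}\langle v_{h+u},v_h\rangle\Big|\le\theta(u):=\|\CE(F_{j,u}\mid\cY)\|_2 .
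\]
For fixed $M$, replace $v_h$ by $\E_{u\in\Psi_M}v_{h+u}$ and apply the Cauchy--Schwarz inequality. This gives
\[
\limsup_{N\to\infty}\Big\|\E_{h\in\Psi_N}v_h\Big\|_2^2\le\E_{u,u'\in\Psi_M}\theta(u-u')\le\E_{u\in\Psi_M-u_M}\theta(u)
\]
for some $u_M\in\Psi_M$. The sets $c_j(\Psi_M-u_M)$ form an additive F\o lner sequence, and $F_j$ is weakly mixing over $\cY$. So the right side tends to $0$ as $M\to\infty$.
\end{proof}

\section{Proof of the mixing theorem}\label{secmixing}

\subsection{Lifting independence from the Kronecker factor}
The following lemma is close in spirit to the disjointness theorems for distal systems in \cite{MRR}.

\begin{lemma}\label{lift}
Let $\cX$ and $\cW$ be factors of a $K$-system, and suppose that the action on $\cX$ is ergodic. If the Kronecker factor $\cZ$ of $\cX$ is independent of $\cW$, then there is a factor $\cY\subseteq\cX$, independent of $\cW$, over which $\cX$ is weakly mixing.
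\end{lemma}

\begin{proof}
Independence from $\cW$ passes to the join of a chain of factors. By Zorn's lemma there is a maximal factor $\cY$ that is independent of $\cW$ and satisfies $\cZ\subseteq\cY\subseteq\cX$. Form $\cY^+$ inside $\cX$. We claim that
\begin{equation}\label{indep}
\CE(w\mid\cY^+)=\int w\qquad\text{for all }w\in L^\infty(\cW).
\end{equation}
This says that $\cY^+$ is independent of $\cW$. Maximality then gives $\cY^+=\cY$, as required. By the Koopman--von Neumann decomposition for $\cW$, it is enough to consider two cases.

Suppose first that $w$ is an eigenfunction. Then $\CE(w\mid\cX)$ is an eigenfunction or zero, so it is $\cZ$-measurable. Hence $\CE(w\mid\cX)=\CE(w\mid\cZ)=\int w$, and \eqref{indep} follows.

Suppose next that $w$ is bounded and orthogonal to the eigenfunctions of $\cW$. In particular $\int w=0$. Put $F=\CE(w\mid\cX)$. For $G\in L^\infty(\cX)$ and $G'=\CE(G\mid\cY\vee\cW)$ we have
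\[
\CE(G\cdot S_hF\mid\cY)=\CE(G\cdot S_hw\mid\cY)=\CE(G'\cdot S_hw\mid\cY).
\]
Approximate $G'$ within $\eps$ in $L^2$ by a finite sum $\sum_ig_iw_i$, with $g_i\in L^\infty(\cY)$ and $w_i\in L^\infty(\cW)$. This changes the last expression by at most $\eps\|w\|_\infty$ in $L^2$, uniformly in $h$. Since $\cY$ and $\cW$ are independent,
\[
\CE(g_iw_i\cdot S_hw\mid\cY)=g_i\int w_i\cdot S_hw ,
\]
and by \eqref{kvn} these integrals tend to $0$ in mean square along every F\o lner sequence. So $F$ is weakly mixing over $\cY$. Theorem~\ref{FZ} now gives $\CE(w\mid\cY^+)=\CE(F\mid\cY^+)=0$.
\end{proof}

\subsection{Joint ergodicity in generic directions}

\begin{proposition}\label{joint}
Let $(X,\cX,\mu,S)$ be an ergodic $K$-system. Let $(b^{(n)})$ be a sequence in $K^k$ such that each proper linear subspace contains only finitely many of its terms. Then for all bounded $F_1,\dots,F_k$,
\[
\lim_{n\to\infty}\limsup_{N\to\infty}\Big|\E_{h\in\Psi_N}\int\prod_{i=1}^kS_{b_i^{(n)}h}F_i\,d\mu-\prod_{i=1}^k\int F_i\,d\mu\Big|=0 .
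\]
\end{proposition}

\begin{proof}
Discarding finitely many $n$, we may assume that the coordinates of each $b^{(n)}$ are distinct and nonzero. Define measures $\rho_{n,N}$ on $X^k$ by
\[
\int G_1\otimes\dots\otimes G_k\,d\rho_{n,N}=\E_{h\in\Psi_N}\int\prod_{i=1}^kS_{b_i^{(n)}h}G_i\,d\mu .
\]
These are joinings: they have marginals $\mu$ and are invariant under the diagonal action. The set of joinings is compact and metrizable for the topology of convergence on products of bounded measurable functions. It therefore suffices to prove the following. If $\rho_n$ is a limit point of $(\rho_{n,N})_N$ for each $n$, and $\rho$ is a limit point of $(\rho_n)_n$, then $\rho$ is the product measure.

Let $\cX_i$ and $\cZ_i$ be the copies of $\cX$ and of its Kronecker factor in the $i$th coordinate. We first show that $\cZ_1,\dots,\cZ_k$ are independent under $\rho$. It is enough to prove that $\int\bigotimes_iG_i\,d\rho=\prod_i\int G_i\,d\mu$ for eigenfunctions $G_i$, say $S_hG_i=\xi_i(h)G_i$. If all the $\xi_i$ are trivial, then the $G_i$ are constant and this is clear. Otherwise the right side is $0$, and
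\[
L:=\Big\{b\in K^k:\prod_i\xi_i(b_ih)=1\text{ for all }h\in K\Big\}
\]
is a proper linear subspace. For large $n$ we have $b^{(n)}\notin L$. The character $h\mapsto\prod_i\xi_i(b^{(n)}_ih)$ is then nontrivial, so its averages over $\Psi_N$ tend to $0$. Thus $\int\bigotimes_iG_i\,d\rho_n=0$ for large $n$, as required.

Now suppose that $\cX_1,\dots,\cX_{j-1},\cZ_j,\dots,\cZ_k$ are independent under $\rho$. Let $\cW$ be the join of all these factors other than $\cZ_j$. By Lemma~\ref{lift}, there is a factor $\cY$ of $X$, over which $\cX$ is weakly mixing, whose copy in the $j$th coordinate is independent of $\cW$. By Lemma~\ref{wm}, the integral $\int\bigotimes_iG_i\,d\rho_n$ does not change when $G_j$ is replaced by $\CE(G_j\mid\cY)$. The same is then true for $\rho$. It follows that $\cX_j$ is independent of $\cW$, so $\cZ_j$ can be replaced by $\cX_j$ in our list. After $k$ steps we find that $\rho$ is the product measure.
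\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixing}]
By \eqref{comm}, each $V_u$ commutes with $\CE(\cdot\mid\cI)$. So $\CE(F_i\mid\cI)$ and $F_i-\CE(F_i\mid\cI)$ are dilation eigenfunctions. Expanding the product, we see that it suffices to prove that
\[
H_n:=\prod_{i=1}^kS_{a_i^{(n)}}F_i
\]
tends weakly to $0$ when $\CE(F_j\mid\cI)=0$ for some $j$. Passing to a subsequence, we may assume that $H_n$ converges weakly to some $H$. We must show that $H=0$.

Enumerate the nonzero linear forms on $K^k\times K^k$ as $L_1,L_2,\dots$. For each $n$, choose $n'$ so large that the following two conditions hold.
\begin{itemize}
\item $|\langle H_n,H_{n'}\rangle-\langle H_n,H\rangle|<1/n$.
\item $L_l(a^{(n)},a^{(n')})\ne0$ for every $l\le n$ such that $L_l$ depends on the second argument.
\end{itemize}
The second condition can be met because $(a^{(n)})$ is generic. The forms which depend only on the first argument are also nonzero at $(a^{(n)},a^{(n')})$ for large $n$. Thus $b^{(n)}:=(a^{(n)},a^{(n')})$ satisfies the hypothesis of Proposition~\ref{joint} in $K^{2k}$, and $\langle H_n,H_{n'}\rangle\to\|H\|_2^2$.

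Put $G_i=F_i$ and $G_{k+i}=\overline{F_i}$. The eigenvalues of these $2k$ functions have product $1$. Applying $V_h$ and using \eqref{comm}, we obtain
\[
\langle H_n,H_{n'}\rangle=\int\prod_{i=1}^{2k}S_{b_i^{(n)}}G_i\,d\mu=\int\prod_{i=1}^{2k}S_{b_i^{(n)}h}G_i\,d\mu\qquad\text{for every }h\in K^\times.
\]
Average this over $h\in\Psi_N$, and let $\mu=\int\mu_x\,d\mu(x)$ be the ergodic decomposition for the translations. Fatou's lemma gives
\[
|\langle H_n,H_{n'}\rangle|\le\int\limsup_{N\to\infty}\Big|\E_{h\in\Psi_N}\int\prod_{i=1}^{2k}S_{b_i^{(n)}h}G_i\,d\mu_x\Big|\,d\mu(x).
\]
For almost every $x$ we have $\int G_j\,d\mu_x=0$, so the integrand tends to $0$ as $n\to\infty$ by Proposition~\ref{joint}. By dominated convergence, $\|H\|_2^2=0$.
\end{proof}

\section{Proofs of the recurrence results}\label{proofs}

\subsection{A family of affine systems}
Fix a probability measure $\sigma$ on $\cM$. Let $\widetilde\Gamma:=(K(\tau)^\times)^s$, a countable abelian group containing $\Gamma$, and let $Y$ be its compact metrizable dual. For $Q\in\widetilde\Gamma$, let $[Q]$ be the function $y\mapsto y(Q)$ on $Y$. Thus $[QQ']=[Q][Q']$. The affine group acts on $\widetilde\Gamma$ by substitution, and hence on $Y$, with
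\[
S_h[Q]=[Q(\tau+h)],\qquad V_u[Q]=[Q(\tau/u)].
\]
These operators satisfy \eqref{comm}.

\begin{lemma}\label{systems}
After passing to a subsequence of $(\Psi_N)$, there are Borel probability measures $\lambda_f$ on $Y$, depending measurably on $f\in\cM$, with the following properties.
\begin{enumerate}
\item For $\sigma$-almost every $f$, the measure $\lambda_f$ is invariant under the affine group, and $[\gamma]=f(\gamma)$ holds $\lambda_f$-almost everywhere for all $\gamma\in\Gamma$.
\item For every $Q\in\widetilde\Gamma$, the functions $f\mapsto\E_{w\in\Psi_N}f(Q(w))$ converge weakly in $L^2(\sigma)$ to
\[
m_Q(f):=\int[Q]\,d\lambda_f .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to a subsequence along which
\[
\varphi(Q):=\lim_{N\to\infty}\E_{w\in\Psi_N}\int f(Q(w))\,d\sigma(f)
\]
exists for every $Q\in\widetilde\Gamma$. The function $\varphi$ is positive definite, because
\[
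\sum_{i,j}c_i\overline{c_j}\,\varphi(Q_i/Q_j)=\lim_{N\to\infty}\E_{w\in\Psi_N}\int\Big|\sum_ic_if(Q_i(w))\Big|^2d\sigma(f).
\]
By Bochner's theorem, $\varphi(Q)=\int[Q]\,d\lambda$ for a unique probability measure $\lambda$ on $Y$. The double F\o lner property makes $\varphi$ invariant under affine substitutions, so $\lambda$ is invariant.

Let $\pi\colon Y\to\cM$ be restriction to $\Gamma$. This map is invariant under the affine group. It sends $\lambda$ to $\sigma$, since $\varphi(\gamma)=\int f(\gamma)\,d\sigma(f)$ for $\gamma\in\Gamma$. Let $\lambda=\int\lambda_f\,d\sigma(f)$ be the disintegration over $\pi$. The disintegration is unique and the affine group is countable, so (1) holds.

For $\gamma\in\Gamma$ we have
\[
\int f(\gamma)m_Q(f)\,d\sigma(f)=\varphi(\gamma Q)=\lim_{N\to\infty}\int f(\gamma)\E_{w\in\Psi_N}f(Q(w))\,d\sigma(f).
\]
The functions $f\mapsto f(\gamma)$ span a dense subspace of $L^2(\sigma)$, which gives (2).
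\end{proof}

\subsection{Proof of Proposition~\ref{key}}
We first note that
\begin{equation}\label{inC}
m_{R\circ g}\in C\qquad\text{for every M\"obius transformation }g\in K(\tau).
\end{equation}
Indeed, $m_{R\circ g}$ is the weak limit of $\E_{w\in\Psi_N}\phi_{g(w)}$. Given a finite set $E$, we can omit the finitely many $w$ with $g(w)\in E\cup\{\infty\}$. The resulting averages lie in $C_E$, which is weakly closed. Taking $g(\tau)=\tau$ and $m:=m_R$ proves (1).

For (2), put $F_i:=[\tau^{e_i}]$ for $0\le i\le k$. For almost every $f$, these are dilation eigenfunctions of the affine system $(Y,\lambda_f)$, since $V_uF_i=f(u^{-e_i})F_i$. For $t\in K\setminus E_0$ define
\[
\kappa_t(f):=\int[P^e]\prod_{i=0}^kS_{a_i(t)}F_i\,d\lambda_f .
\]
By \eqref{step}, we have $m_{R(t*\tau)}=\kappa_t\phi_t$. Since $P(t)\neq0$, the map $\tau\mapsto t*\tau$ is a M\"obius transformation, and \eqref{inC} gives
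\begin{equation}\label{onestep}
\kappa_t\phi_t\in C .
\end{equation}

Let $t$ run through an enumeration of $K\setminus E_0$. By Lemma~\ref{identity} and Theorem~\ref{mixing}, for almost every $f$,
\begin{equation}\label{kappa}
\kappa_t(f)\longrightarrow\kappa(f):=\int[P^e]\prod_{i=0}^k\CE_{\lambda_f}(F_i\mid\cI)\,d\lambda_f .
\end{equation}
After modification on a null set, $\kappa$ is Borel and $|\kappa|\le1$. By dominated convergence, for each $\eps>0$ there is a finite set $E\supseteq E_0$ such that $\|\kappa_t-\kappa\|_{L^2(\sigma)}<\eps$ for all $t\notin E$.

Now let $\phi\in C$. Since $\phi\in C_E$, there is a finite convex combination $\sum_{t\notin E}c_t\phi_t$ within $\eps$ of $\phi$. Then
\[
\Big\|\kappa\phi-\sum_tc_t\kappa_t\phi_t\Big\|_2\le\Big\|\phi-\sum_tc_t\phi_t\Big\|_2+\sum_tc_t\|\kappa-\kappa_t\|_2\le2\eps .
\]
By \eqref{onestep}, the sum on the left lies in $C$. As $C$ is closed, $\kappa\phi\in C$. This proves (2).

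For (3), suppose that $\kappa(f)=1$. The integrand in \eqref{kappa} has modulus at most $1$, so it equals $1$ almost everywhere with respect to $\lambda_f$. In particular, $\CE_{\lambda_f}(F_i\mid\cI)$ has the same $L^2$ norm as $F_i$, and therefore equals $F_i$. Thus every $F_i$ is translation invariant, and $[P^e]F_0F_1\cdots F_k=1$. By \eqref{normal},
\[
[R]=[P^e]\prod_{i=1}^kS_{-r_i}F_i=[P^e]\prod_{i=1}^kF_i=\overline{F_0}=[\tau^{-\omega}]\qquad\lambda_f\text{-almost everywhere}.
\]
Hence $m=m_{\tau^{-\omega}}$ almost everywhere on $\{\kappa=1\}$.

Finally, $w\mapsto f(w^{-\omega})$ is a character of $K^\times$, and it is trivial exactly when $f\in\cM_\omega$. Since $(\Psi_N)$ is a F\o lner sequence for $K^\times$, the averages of this character over $\Psi_N$ tend to $\one_{\cM_\omega}(f)$. Lemma~\ref{systems}(2) gives $m_{\tau^{-\omega}}=\one_{\cM_\omega}$, which proves (3). \qed

\medskip
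This completes the proofs of Theorems~\ref{spectral}, \ref{recurrence} and~\ref{thmain}, and hence of Theorems~\ref{th1}, \ref{th1density} and~\ref{conic}.

\subsection{The remaining applications}
Applying Theorem~\ref{spectral} to a total variation measure gives the following. For every complex Borel measure $\sigma'$ on $\cM$ there is a Borel set $B$ with $1\in B\subseteq\cM_\omega$ such that
\begin{equation}\label{complex}
\sigma'(B)\text{ is a limit of convex combinations of the numbers }\int\phi_t\,d\sigma' .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{equi}]
Here $s=1$ and $\omega=\pm1$, so $\cM_\omega=\{1\}$. Let $L\subseteq\cM\setminus\{1\}$ be compact. We claim that $0$ is a uniform limit on $L$ of convex combinations of the $\phi_t$. If not, the Hahn--Banach theorem gives a complex measure $\sigma'$ on $L$ with $\operatorname{Re}\int\phi_t\,d\sigma'\ge1$ for all $t$. This contradicts \eqref{complex}, since $\sigma'(\{1\})=0$.

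Write $\cM\setminus\{1\}$ as an increasing union of compact sets $L_n$. By the claim, we can choose $\nu_n$ with $|\int\phi_t\,d\nu_n(t)|<1/n$ on $L_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{triples}]
(1) Put $(x,y,z)=(t^2-1,2t,t^2+1)$. The tuple $(x/y,y/z,z/x)$ is admissible. At infinity it has order $\omega=(-1,1,0)$ and leading coefficients $(1/2,2,1)=2^\omega$, so infinity is neutral. Apply Theorem~\ref{thmain} and clear denominators.

For the other two parts we use
\[
R(t)=\Big(\frac{t^2-1}{t^2+1},\frac{2t}{t^2+1}\Big),
\]
which satisfies $R_1^2+R_2^2=1$. Infinity is a neutral point of order $\omega=(0,1)$, so $\cM_\omega$ consists of the characters that are trivial on the second factor of $\Gamma$.

(2) Extend each $f_i$ to a character of $K^\times$. Let $(r_1,r_2)\in\Gamma$ act on the $2n$-dimensional torus by rotation through $(f_i(r_j))_{i,j}$. Theorem~\ref{recurrence}, applied to a small ball, gives $t$ with $|f_i(R_j(t))-1|<\eps/2$ for all $i,j$. Choose $z\in D^\times$ with $zR_1(t),zR_2(t)\in D$. Replacing $z$ by a suitable positive power, we may assume that $|f_i(z)-1|<\eps/2$ for all $i$. Take $x=zR_1(t)$ and $y=zR_2(t)$.

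(3) Take the system in \eqref{corr}. Replace $\mu$ by an ergodic component which gives $A$ positive measure and vanishes on each of the countably many $\mu$-null cylinder sets. It suffices to find $t$ and $w\in\Lambda'$ with
\begin{equation}\label{quad}
\mu\big(A\cap T_{R_1(t)}^{-1}A\cap T_{R_2(t)/w}^{-1}A\big)>0 .
\end{equation}
Indeed, clearing denominators and using \eqref{corr} then gives $z\in\Lambda$ such that $x=zR_1(t)$ and $y=zR_2(t)/w$ lie in $\Lambda$.

Let $\Lambda'$ have density $\beta>0$ along a F\o lner sequence $(\Phi'_M)$. Let $G$ be a weak limit point of $\E_{w\in\Phi'_M}\one_{\Lambda'}(w)T_{1/w}\one_A$. Then $\int G\,d\mu=\beta\mu(A)$, and by \eqref{kvn} the function $G$ lies in the closed span of the eigenfunctions. By ergodicity, $G$ is within $\eps$ in $L^2$ of a finite sum $\beta\mu(A)+\sum_jG_j$, where the $G_j$ are eigenfunctions with nontrivial eigenvalues $g_j$. Therefore
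\[
I(r_1,r_2):=\int\one_A\cdot T_{r_1}\one_A\cdot T_{r_2}G\,d\mu
\]
is uniformly within $\eps$ of
\[
\beta\mu(A)\,\mu(A\cap T_{r_1}^{-1}A)+\sum_jg_j(r_2)\int\one_AG_j\cdot T_{r_1}\one_A\,d\mu .
\]
By the spectral theorem, this is the Fourier transform of a complex measure $\sigma'$ on $\cM$. Only the first term contributes to the restriction of $\sigma'$ to $\cM_\omega$. That restriction is thus a positive measure, with mass at least $\beta\mu(A)^3$ at the trivial character. By \eqref{complex}, there is $t$ with $I(R(t))>\beta\mu(A)^3-2\eps$, which is positive for small $\eps$. The definition of $G$ now gives \eqref{quad} for some $w\in\Lambda'$.
\end{proof}

\subsection{Further discussions}\label{further}

\subsubsection{Two irreducible quadratic factors}
Suppose that $-(a+b)c$ is a square but $-ac$ and $-bc$ are not, as for $x^2+y^2=2z^2$ over $\Z$. The parametrization of $x/y$ then takes the value $1$, but it is a quotient of two irreducible quadratics. The group law of one of them turns the other into an irreducible quadratic in $\tau$ which varies with $t$. This is not a translate of a dilation eigenfunction, and Theorem~\ref{mixing} does not apply. Over $\N$, this case is known conditionally on an Elliott-type conjecture for pairs of binary quadratic forms \cite{FKM2}. We have not been able to remove that condition.

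\subsubsection{Triples}
Corollary~\ref{triples}(1) falls short of a monochromatic Pythagorean triple because $k_1,k_2,k_3$ may differ. Making them equal is a double recurrence problem. It is not determined by a spectral measure, so Theorem~\ref{spectral} does not address it.

\subsubsection{Quantitative aspects}
Our argument is qualitative. Unlike \cite{DFKS,FKM2,FKM1}, it produces infinitely many parameters rather than a set of positive additive density. Over $\N$, Xiao \cite{Xi} has obtained explicit bounds for Pythagorean pairs in boxes of prime powers. It would be interesting to have bounds of this kind that are uniform in the field.

\end{document}
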